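\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcounter{step}
\newcommand{\step}[1]{\par\medskip\refstepcounter{step}\noindent(\thestep)~\emph{#1}\par\medskip}
\newcommand{\co}{\overline}

\title{Net-free graphs and the Erd\H{o}s--Hajnal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \textit{net} is the six-vertex graph consisting of a triangle with a leaf attached to each of its vertices. We prove that the net satisfies the Erd\H{o}s--Hajnal conjecture: for some $c>0$, every $n$-vertex graph with no induced net has a clique or a stable set of size at least $n^c$. This case was left open by Nguyen, Scott, and Seymour, and the best previous bound was $2^{(\log n)^{1-o(1)}}$.

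More generally, we show that the Erd\H{o}s--Hajnal property is preserved by attaching a leaf to a vertex whose neighbors form a clique and have exactly one non-neighbor each. This settles a second six-vertex graph, the antenna, and also gives a short proof of the known case of the five-vertex path.

The main step is to partition the neighborhood of a vertex into successive maximum stable sets, and to show that a typical vertex outside the neighborhood has neighbors in only a few of them.
\end{abstract}

\maketitle

\section{Introduction}

All graphs are finite and simple. For a graph $G$, we write $|G|$ for its number of vertices, $\co{G}$ for its complement, and $\alpha(G)$ and $\omega(G)$ for the largest size of a stable set and of a clique. A \textit{leaf} is a vertex of degree one, and $P_k$ is the $k$-vertex path. We call $G$ \textit{$H$-free} if it has no induced subgraph isomorphic to $H$, and \textit{$\mathcal{F}$-free} if it is $H$-free for all $H\in\mathcal{F}$. A set $\mathcal{F}$ of graphs has the \textit{Erd\H{o}s--Hajnal property} if, for some $c>0$, every $\mathcal{F}$-free graph $G$ satisfies $\max\{\alpha(G),\omega(G)\}\geq |G|^c$; a graph $H$ has the property if $\{H\}$ does. The property passes from a graph to its complement and to its induced subgraphs. Erd\H{o}s and Hajnal \cite{eh} conjectured that every graph has it; see \cite{survey} for background. This paper is about the \textit{net}, which consists of a triangle with a leaf attached to each of its vertices.

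To \textit{substitute} a graph $B$ for a vertex $u$ of a graph $A$ is to replace $u$ by a copy of $B$ whose vertices are all adjacent to the former neighbors of $u$. A graph is \textit{prime} if it does not arise in this way from two smaller graphs. The conjecture reduces to prime graphs:

\begin{theorem}[Alon, Pach, Solymosi \cite{aps}]\label{thm:aps}
If $A$ and $B$ have the Erd\H{o}s--Hajnal property, then so does every graph obtained by substituting $B$ for a vertex of $A$.
\end{theorem}

There are four prime graphs on five vertices: the \textit{bull} (the net minus a leaf), the five-cycle, $P_5$, and the \textit{house} $\co{P_5}$. The bull was settled by Chudnovsky and Safra \cite{bull}, the five-cycle by Chudnovsky, Scott, Seymour, and Spirkl \cite{c5}, and the last two by Nguyen, Scott, and Seymour \cite{p5}.

The prime graphs on six vertices form thirteen complementary pairs, and five of these pairs are known to have the property (see \cite{tn} for the list). Two are due to Nguyen, Scott, and Seymour \cite{nss}, two to Huang, Ju, and Zhou \cite{hjz}, and one to Tran and Nguyen \cite{tn}. The net is not among them, and is singled out in \cite{nss} as an open case. It is proved there that the net and its complement have the property \textit{together}. For net-free graphs alone, the strongest result we know is the following:

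\begin{theorem}[Nguyen; see Section 8.4 in \cite{thesis}]\label{thm:near}
Every $n$-vertex net-free graph has a clique or a stable set of size at least $2^{(\log n)^{1-o(1)}}$.
\end{theorem}

We improve \ref{thm:near} to the conjectured polynomial bound. We also settle the \textit{antenna}, which is the prime graph obtained from the house by attaching a leaf to its \textit{roof}, the vertex of degree two in its triangle.

\begin{theorem}\label{thm:net}
The net and the antenna each have the Erd\H{o}s--Hajnal property.
\end{theorem}

Both cases come from a single operation:

\begin{theorem}\label{thm:main}
Let $J$ be a graph with the Erd\H{o}s--Hajnal property, and let $m\in V(J)$. Suppose that the neighbors of $m$ are pairwise adjacent, and that each of them has degree $|J|-2$. Then the graph obtained from $J$ by attaching a leaf to $m$ has the Erd\H{o}s--Hajnal property.
\end{theorem}

To deduce \ref{thm:net}, take $J$ to be the bull and $m$ its vertex of degree two, or take $J$ to be the house and $m$ its roof. One can also take $J=P_4$ and $m$ an end of the path. Since our proof does not use the theorem of \cite{p5} on $P_5$, this gives a new proof of it.

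Nguyen, Scott, and Seymour \cite{nss} showed how to run an induction on $H$ when both $H$ and $\co{H}$ have a leaf: one leaf deals with sparse graphs and the other with dense graphs. The complements of the net and the antenna have no leaves. In Section~\ref{sec:reduction}, we show that an auxiliary graph, which we call a ``probe,'' can take the place of a leaf. In Section~\ref{sec:probe}, we construct the probes we need and prove \ref{thm:main}.

\section{The reduction}\label{sec:reduction}

We identify a set of vertices of a graph $G$ with the subgraph it induces. For $v\in V(G)$ and $X,Y\subseteq V(G)$, let $N_X(v)$ be the set of neighbors of $v$ in $X$, let $N_X(Y)=\bigcup_{u\in Y}N_X(u)$, and let $N(v)=N_{V(G)}(v)$. A \textit{copy} of a graph $K$ in $G$ is an isomorphism from $K$ to an induced subgraph of $G$. A set $X\subseteq V(G)$ is \textit{$\varepsilon$-restricted} if it induces a subgraph of maximum degree at most $\varepsilon|X|$ in one of $G$ and $\co{G}$. We use two results that produce such sets.

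\begin{theorem}[R\"odl \cite{rodl}]\label{thm:rodl}
For every graph $H$ and every $\varepsilon\in(0,1/2)$, there exists $\delta>0$ such that every $H$-free graph $G$ has an $\varepsilon$-restricted set of size at least $\delta|G|$.
\end{theorem}

The second is a special case of the theorem that every finite set of graphs with the Erd\H{o}s--Hajnal property is ``viral.'' Note that it remains true when $d$ is increased.

\begin{theorem}[Buci\'c, Fox, Pham \cite{bfp}]\label{thm:viral}
Suppose that $\{K,H\}$ has the Erd\H{o}s--Hajnal property. Then there exists $d>0$ such that, for all $\varepsilon\in(0,1/2)$, every $H$-free graph $G$ with at most $(\varepsilon^d|G|)^{|K|}$ copies of $K$ has an $\varepsilon$-restricted set of size at least $\varepsilon^d|G|$.
\end{theorem}

A graph $K$ is a \textit{probe} for a graph $H$ if there is a set $C\subseteq V(K)$ with $|C|\geq 2$ that has the following property.
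\begin{itemize}
\item Let $G$ be an $H$-free graph, let $v,p\in V(G)$ be distinct and non-adjacent, let $T\subseteq N(v)\setminus N(p)$ be stable, and let $\varphi$ be a copy of $K$ in $N(v)\cap N(p)$. If some vertex of $\varphi(C)$ has no neighbor in $T$, then at least two vertices of $\varphi(C)$ have no neighbor in $T$.
\end{itemize}

The next result is the core of the paper. The case of two leaves is due to Nguyen, Scott, and Seymour \cite{nss}, and our choice of $X$ below is a form of their ``iterative sparsification.'' The use of a smallest counterexample to $\alpha(G)\omega(G)\geq|G|^\tau$ follows \cite{c5}, and the sets $N(v)\cap N(p)$ appear in the ``combs'' of \cite{c5,p5}. The new ingredients are probes and the layers counted in \eqref{st:many} and \eqref{st:few}.

\begin{theorem}\label{thm:reduction}
For each $i\in\{1,2\}$, let $H_i$ and $K_i$ be graphs such that either $K_i$ is obtained from $H_i$ by deleting a leaf, or $K_i$ is a probe for $H_i$. If $\{K_1,\co{H_2}\}$ and $\{K_2,\co{H_1}\}$ have the Erd\H{o}s--Hajnal property, then so does $\{H_1,\co{H_2}\}$.
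\end{theorem}

\begin{proof}
Let $h=\max\{|K_1|,|K_2|,2\}$ and $y_0=(100h)^{-2}$. By \ref{thm:rodl} and \ref{thm:viral}, there is an integer $d\geq 2$ such that every $H_1$-free graph $G$ has a $y_0$-restricted set of size at least $y_0^d|G|$, and the conclusion of \ref{thm:viral} holds with exponent $d-1$ for both $(K_1,\co{H_2})$ and $(K_2,\co{H_1})$. Put
\[
b=dh(d+1),\qquad \theta=\frac{1}{2(b+1)},\qquad \tau=\frac{\theta}{2dh}.
\]
It is enough to show that $\alpha(G)\omega(G)\geq|G|^\tau$ for every $\{H_1,\co{H_2}\}$-free graph $G$. Let $G$ be a counterexample with $n=|G|$ minimum. Then $n\geq 2$, so $2\leq\alpha(G)\omega(G)<n^\tau$.

Let $\eta=n^{-1/(2d)}$. As $n^\tau>2$ and $b\geq 12$, we have $\eta<2^{-2h(b+1)}\leq y_0$. Hence there is a smallest $y\in[\eta,y_0]$ for which $G$ has a $y$-restricted set $X$ with $|X|\geq y^dn$. After replacing $G$ by $\co{G}$ and exchanging the indices $1$ and $2$ if necessary, $X$ has maximum degree at most $y|X|$. Write $K=K_1$. Let $S$ be a maximum stable set of $X$, and let $a=|S|$.

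\step{\label{st:numbers} We have $\eta\leq a\eta\leq y^{b+1}$.}

Since $|X|\geq\eta^dn=\sqrt{n}$, we have $y|X|\geq 1$. Therefore
\[
n^\tau>a\geq\frac{|X|}{y|X|+1}\geq\frac{1}{2y},
\]
which gives $y>n^{-2\tau}$. Also $(2b+3)\tau\leq 3/(4dh)\leq 1/(2d)$. It follows that $a\eta\leq n^{\tau-(2b+3)\tau}=n^{-2\tau(b+1)}\leq y^{b+1}$. This proves \eqref{st:numbers}.

\step{\label{st:alpha} Every $A\subseteq V(G)$ satisfies $\alpha(A)\geq(|A|/n)^\tau a$. In particular, if $|A|\geq y^{b+1}n$, then $\alpha(A)\geq a\sqrt{y}$.}

The first assertion is clear if $A=V(G)$. Otherwise, the minimality of $n$ gives $\alpha(A)\geq|A|^\tau/\omega(G)\geq(|A|/n)^\tau\alpha(G)$, and $\alpha(G)\geq a$. The second assertion follows because $(b+1)\tau\leq 1/2$. This proves \eqref{st:alpha}.

\step{\label{st:rich} Let $D\subseteq V(G)$ have size $\beta n$, where $\eta\leq\beta<y$. Then $D$ is not $\beta$-restricted, and there are more than $\beta^{dh}n^{|K|}$ copies of $K$ in $D$.}

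By the minimality of $y$, no subset of $D$ of size at least $\beta^dn=\beta^{d-1}|D|$ is $\beta$-restricted. Since $D$ is $\co{H_2}$-free, the choice of $d$ implies that $D$ has more than $(\beta^dn)^{|K|}\geq\beta^{dh}n^{|K|}$ copies of $K$. This proves \eqref{st:rich}.

\step{\label{st:W} There is a set $W\subseteq X\setminus S$ with $y^{d+1}n\leq|W|<yn$ such that $|N_S(u)|\leq 4ya$ for every $u\in W$, and $|N_S(I)|\geq|I|$ for every stable set $I\subseteq W$.}

At most $ya|X|$ edges of $X$ have an end in $S$, so at most $|X|/4$ vertices of $X$ have more than $4ya$ neighbors in $S$. By \eqref{st:numbers}, we also have $|S|\leq a\eta n\leq y^{b+1}n\leq|X|/4$. Thus at least $|X|/2\geq y^dn/2$ vertices of $X\setminus S$ have at most $4ya$ neighbors in $S$. Since $y^{d+1}n\geq\eta n\geq 1$, we have $\lceil y^{d+1}n\rceil\leq 2y^{d+1}n\leq y^dn/2<yn$. Let $W$ consist of $\lceil y^{d+1}n\rceil$ of these vertices. If $I\subseteq W$ is stable, then so is $I\cup(S\setminus N_S(I))$, and the maximality of $S$ gives $|N_S(I)|\geq|I|$. This proves \eqref{st:W}.

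\step{\label{st:leaf} $K$ is a probe for $H_1$.}

If not, then $K$ is obtained from $H_1$ by deleting a leaf; let $u$ be the neighbor of that leaf. By \eqref{st:numbers} and \eqref{st:rich}, there are more than $y^bn^{|K|}$ copies of $K$ in $W$. So there is a copy $\psi$ of $K\setminus\{u\}$ in $W$ such that the set $A$ of vertices of $W$ that extend $\psi$ to a copy of $K$ has size more than $y^bn$. Let $S_0$ be the set of vertices of $S$ with a neighbor in the image of $\psi$. An edge between $A$ and $S\setminus S_0$ would yield a copy of $H_1$, so $N_S(A)\subseteq S_0$. Now \eqref{st:W} gives $\alpha(A)\leq|S_0|\leq 4hya<a\sqrt{y}$, contrary to \eqref{st:alpha}. This proves \eqref{st:leaf}.

\medskip
Let $C\subseteq V(K)$ be as in the definition of a probe. By \eqref{st:rich}, some $v\in W$ has more than $|W|^2/n\geq y^{2d+2}n\geq y^bn$ neighbors in $W$. Put
\[
R=N_W(v),\qquad P=S\setminus N(v).
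\]
Partition $R$ into non-empty \textit{layers} $I_1,\ldots,I_t$, where each $I_j$ is a maximum stable set of $R_j=R\setminus(I_1\cup\cdots\cup I_{j-1})$. For $p\in P$, let $\lambda(p)$ be the number of layers in which $p$ has a neighbor. We bound the sum of these numbers in two ways.

\step{\label{st:many} We have $\sum_{p\in P}\lambda(p)\geq|R|/4$.}

Let $j$ be such that $|R_j|\geq|R|/2$. Then $|I_j|\geq a\sqrt{y}\geq 8ya$ by \eqref{st:alpha}, and so \eqref{st:W} gives
\[
|N_P(I_j)|\geq|N_S(I_j)|-|N_S(v)|\geq|I_j|-4ya\geq|I_j|/2.
\]
These layers together contain more than half of $R$, and $\sum_{p\in P}\lambda(p)=\sum_{j=1}^t|N_P(I_j)|$. This proves \eqref{st:many}.

\step{\label{st:few} Every $p\in P$ satisfies $\lambda(p)\leq\eta n+2n^\theta|N_R(p)|^{1-\theta}/a$.}

Let $B=N_R(p)$. For $u\in B\cap I_j$, let $s(u)=|B\cap I_j|$, and let $Y(u)$ be the set of vertices of $B\cap R_j$ with no neighbor in $I_j\setminus B$. Then $\lambda(p)=\sum_{u\in B}1/s(u)$. The union of $I_j\setminus B$ with any stable subset of $Y(u)$ is a stable subset of $R_j$, so the maximality of $I_j$ implies that $s(u)\geq\alpha(Y(u))$.

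We claim that every $D\subseteq B$ with $|D|\geq\eta n$ contains a vertex $u$ with $s(u)\geq(|D|/n)^\theta a$. Let $\beta=|D|/n$; then $\beta<y$ because $D\subseteq W$. Consider a copy $\varphi$ of $K$ in $D$. Let $j$ be minimum such that $I_j$ meets $\varphi(C)$, and let $u\in I_j\cap\varphi(C)$. Then $\varphi(C)\subseteq B\cap R_j$. The set $T=I_j\setminus B$ is a stable subset of $N(v)\setminus N(p)$ in which $u$ has no neighbor. As $K$ is a probe for $H_1$, a second vertex of $\varphi(C)$ has no neighbor in $T$, and this vertex belongs to $Y(u)$.

Thus the image of every copy of $K$ in $D$ contains distinct vertices $u,u'$ with $u'\in Y(u)$. The number of copies is therefore at most $h^2n^{|K|-1}\max_{u\in D}|Y(u)|$. By \eqref{st:rich}, and since $\beta<h^{-2}$, some $u\in D$ satisfies $|Y(u)|\geq\beta^{dh}n/h^2\geq\beta^{2dh}n$. By \eqref{st:alpha}, we obtain $s(u)\geq\alpha(Y(u))\geq\beta^{2dh\tau}a=\beta^\theta a$, as claimed.

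Now list the vertices of $B$ as $u_1,\ldots,u_{|B|}$ in non-decreasing order of $s$. For $i\geq\eta n$, the claim applied to $\{u_1,\ldots,u_i\}$ shows that $s(u_i)\geq(i/n)^\theta a$. For smaller $i$, we use $s(u_i)\geq 1$. Since $\theta\leq 1/2$, this gives
\[
\lambda(p)\leq\eta n+\frac{n^\theta}{a}\sum_{i=1}^{|B|}i^{-\theta}\leq\eta n+\frac{2n^\theta|B|^{1-\theta}}{a}.
\]
This proves \eqref{st:few}.

\medskip
By \eqref{st:W}, the average of $|N_R(p)|$ over the $a$ vertices $p\in S$ is at most $4y|R|$. Hence \eqref{st:few} and the concavity of $z\mapsto z^{1-\theta}$ give
\[
\sum_{p\in P}\lambda(p)\leq a\eta n+2n^\theta(4y|R|)^{1-\theta}=a\eta n+8y|R|\left(\frac{n}{4y|R|}\right)^{\theta}.
\]
Recall that $|R|\geq y^bn$. The first term is then at most $y|R|$ by \eqref{st:numbers}, and the second is at most $8y^{1-(b+1)\theta}|R|=8\sqrt{y}\,|R|$. So the sum is at most $9\sqrt{y}\,|R|<|R|/4$, which contradicts \eqref{st:many}.
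\end{proof}

\section{The probe}\label{sec:probe}

Let $L$ be a graph with at least one vertex. Let $L^+$ be obtained from $L$ by attaching one new leaf to every vertex. Let $L^*$ be obtained from $L^+$ by adding two non-adjacent vertices: a \textit{hub}, whose neighborhood is $V(L)$, and an \textit{apex}, whose neighborhood is $V(L^+)$. For example, if $L$ has two vertices, then $L^*$ is the complement of the net when they are adjacent, and the complement of the antenna when they are not.

For graphs $A$ and $B$, let $A[B]$ be the graph obtained by substituting $B$ for every vertex of $A$. We call the $|A|$ resulting copies of $B$ its \textit{blocks}. Choosing one vertex from each block gives an induced subgraph isomorphic to $A$.

\begin{lemma}\label{lem:probe}
Let $L$ be a graph with at least one vertex that has the Erd\H{o}s--Hajnal property. Then there is a graph $Q$ with the Erd\H{o}s--Hajnal property such that $Q^+$ is a probe for $L^*$.
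\end{lemma}

\begin{proof}
Let $k=|L|$ and $M=L[L]$. If the vertices of $M$ are colored red and blue, then either some block is entirely red or every block has a blue vertex. In both cases there is a monochromatic copy of $L$.

Let $M_0$ be the one-vertex graph, and let $M_r=M[M_{r-1}]$ for $r\geq 1$. An $M$-free subset of $M_r$ is disjoint from one of the $k^2$ blocks. By induction on $r$, it therefore has size at most $(1-k^{-2})^r|M_r|$. Fix $r\geq 1$ with $(1-k^{-2})^r<k^{-2}$, and let
\[
Q=P_2[L[M_r]].
\]
By \ref{thm:aps}, $Q$ has the Erd\H{o}s--Hajnal property. We show that $Q^+$ is a probe for $L^*$, with $C=V(Q)$.

Let $G$ be $L^*$-free, let $v,p\in V(G)$ be distinct and non-adjacent, let $T\subseteq N(v)\setminus N(p)$ be stable, and identify $Q^+$ with an induced subgraph of $N(v)\cap N(p)$. Suppose that exactly one vertex $x$ of $Q$ has no neighbor in $T$. Let $Z$ be the block of $Q$ that does not contain $x$. Then $Z$ is isomorphic to $L[M_r]$, and each of its vertices is adjacent to $x$ and has a neighbor in $T$.

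\step{\label{st:thin} For every $q\in T$, the set $N_Z(q)$ is $M$-free.}

Otherwise, color the vertices of a copy of $M$ in $N_Z(q)$ according to whether or not the leaves attached to them in $Q^+$ are adjacent to $q$. A monochromatic copy of $L$, together with its attached leaves, forms a copy of $L^+$. If $q$ is adjacent to all these leaves, then we obtain $L^*$ with hub $x$ and apex $q$. If $q$ is adjacent to none of them, then we obtain $L^*$ with hub $q$ and apex $p$. Both are impossible. This proves \eqref{st:thin}.

\medskip
Let $Z_1,\ldots,Z_k$ be the blocks of $Z$, each isomorphic to $M_r$. For every $z\in Z$, fix a neighbor $q(z)\in T$. Choose $z_i\in Z_i$ uniformly at random, independently for $i=1,\ldots,k$. For $i\neq j$, by \eqref{st:thin} and the choice of $r$, the probability that $q(z_i)$ is adjacent to $z_j$ is less than $k^{-2}$. So for some choice, $q(z_i)$ is adjacent to $z_j$ only when $i=j$. Since $T$ is stable, the vertices $z_1,\ldots,z_k,q(z_1),\ldots,q(z_k)$ then form a copy of $L^+$. Adding $p$ as the hub and $v$ as the apex gives a copy of $L^*$ in $G$, a contradiction.
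\end{proof}

The probe $Q^+$ is much larger than $L^*$, but it differs from $Q$ only by leaves, and \ref{thm:reduction} lets us remove those one at a time.

\begin{proof}[Proof of \ref{thm:main}]
Let $H$ be obtained from $J$ by attaching a leaf $w$ to $m$, and let $E$ be the set of neighbors of $m$ in $J$. We use induction on $|J|$. If $|J|=1$, then $H=P_2$ and there is nothing to prove, so let $|J|\geq 2$.

Each vertex of $E$ has a unique non-neighbor in $J$, which lies outside $E\cup\{m\}$. If distinct $e,e'\in E$ have the same non-neighbor, then $H$ is obtained from $H\setminus\{e'\}$ by substituting $P_2$ for $e$. In that case, the result follows from \ref{thm:aps} and the inductive hypothesis applied to $J\setminus\{e'\}$. So we may suppose that these non-neighbors are all distinct.

Let $L=\co{J}\setminus(E\cup\{m\})$. Then $L$ has at least one vertex, and it has the Erd\H{o}s--Hajnal property because $J$ does. Moreover, $\co{H}$ is an induced subgraph of $L^*$: the hub is $m$, the apex is $w$, and the vertices of $E$ are among the leaves added in $L^+$. Let $Q$ be given by \ref{lem:probe}. Every $\co{H}$-free graph is $L^*$-free, so $Q^+$ is a probe for $\co{H}$. Let $Q=Q_0,Q_1,\ldots,Q_{|Q|}=Q^+$ be the graphs obtained by attaching the leaves of $Q^+$ one by one.

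\step{\label{st:pairs} For every $i\in\{0,\ldots,|Q|\}$, the set $\{Q_i,\co{H}\}$ has the Erd\H{o}s--Hajnal property.}

This holds for $i=0$ by the choice of $Q$. For $i\geq 1$, apply \ref{thm:reduction} with $(H_1,K_1)=(Q_i,Q_{i-1})$ and $(H_2,K_2)=(H,J)$. The set $\{Q_{i-1},\co{H}\}$ has the property by induction on $i$, and $\{J,\co{Q_i}\}$ has it because $J$ does. This proves \eqref{st:pairs}.

\medskip
Finally, apply \ref{thm:reduction} with $(H_1,K_1)=(\co{H},Q^+)$ and $(H_2,K_2)=(H,J)$. The set $\{Q^+,\co{H}\}$ has the property by \eqref{st:pairs}, and $\{J,H\}$ has it because $J$ does. Since $H_1=\co{H_2}=\co{H}$, we conclude that $\co{H}$ has the Erd\H{o}s--Hajnal property, and therefore so does $H$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aps} N.~Alon, J.~Pach, and J.~Solymosi. Ramsey-type theorems with forbidden subgraphs. \textit{Combinatorica}, 21:155--170, 2001.

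\bibitem{bfp} M.~Buci\'c, J.~Fox, and H.~T. Pham. Equivalence between Erd\H{o}s--Hajnal and polynomial R\"odl and Nikiforov conjectures. arXiv:2403.08303, 2024.

\bibitem{survey} M.~Chudnovsky. The Erd\H{o}s--Hajnal conjecture---a survey. \textit{J. Graph Theory}, 75:178--190, 2014.

\bibitem{bull} M.~Chudnovsky and S.~Safra. The Erd\H{o}s--Hajnal conjecture for bull-free graphs. \textit{J. Combin. Theory Ser. B}, 98:1301--1310, 2008.

\bibitem{c5} M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl. Erd\H{o}s--Hajnal for graphs with no 5-hole. \textit{Proc. Lond. Math. Soc.}, 126:997--1014, 2023.

\bibitem{eh} P.~Erd\H{o}s and A.~Hajnal. Ramsey-type theorems. \textit{Discrete Appl. Math.}, 25:37--52, 1989.

\bibitem{hjz} S.~Huang, Y.~Ju, and Y.~Zhou. Erd\H{o}s--Hajnal conjecture beyond five-vertex graphs. arXiv:2606.06258, 2026.

\bibitem{thesis} T.~Nguyen. \textit{Induced subgraph density}. PhD thesis, Princeton University, 2025.

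\bibitem{nss} T.~Nguyen, A.~Scott, and P.~Seymour. Induced subgraph density. IV. New graphs with the Erd\H{o}s--Hajnal property. arXiv:2307.06455, 2023.

\bibitem{p5} T.~Nguyen, A.~Scott, and P.~Seymour. Induced subgraph density. VII. The five-vertex path. arXiv:2312.15333, 2023.

\bibitem{rodl} V.~R\"odl. On universality of graphs with uniformly distributed edges. \textit{Discrete Math.}, 59:125--134, 1986.

\bibitem{tn} V.-H. Tran and T.~M. Nguyen. The Erd\H{o}s--Hajnal property for the six-vertex graph with edge set $\{ab,bc,cd,de,af,bf,df\}$. arXiv:2608.28551, 2026.

\end{thebibliography}

\end{document}
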